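\documentclass[reqno, a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathbb T}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\ad}{{\rm ad}}

\begin{document}

\title[Singular traces and characters]{Singular traces and the characters of the unitary group of a Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all indecomposable characters of the unitary group of a separable Hilbert space, with no continuity assumption. Up to a character of the centre, each nontrivial one lives on the unitary group of an operator ideal. There it is the product of a determinant, a regularised Edrei--Voiculescu character and the function $\exp(-\varphi(|u-1|^2))$, where $\varphi$ is a uniquely determined positive singular trace. Every positive singular trace on every ideal occurs.
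\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

J.~Dixmier~\cite{D} showed that $B(H)$ carries traces which are not normal, and A.~Connes~\cite{C} made them the integral of noncommutative geometry. These traces are built from generalised limits, and different conditions on the limit give different classes of traces; see~\cite{KSS,SSUZ,SUZ}. One would like to have an intrinsic description of singular traces, in which they arise as the solution of a classification problem that does not mention them.

In this paper such a description is given in terms of the unitary group $U(H)$. We classify the finite factor representations of this group, and singular traces turn out to be parameters of the classification. Neither an ideal nor a linear functional is given in advance: both are recovered from positive definiteness and invariance under conjugation.

\subsection{Singular traces}
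Let $H$ be a separable infinite-dimensional complex Hilbert space. An \emph{ideal} means a two-sided ideal $\I\ne B(H)$ of $B(H)$, possibly zero, and $\I_{sa}$ is its self-adjoint part. We write $\mathcal K$, $\mathcal L_1$, $\mathcal L_2$ for the compact, trace class and Hilbert--Schmidt operators, and $\mu(T)$ for the sequence of singular values of $T$. The ideal $\I^2$ has positive cone $\{T^*T:T\in\I\}$. Every ideal $\mathcal J$ is the square of $\mathcal J^{1/2}=\{T:T^*T\in\mathcal J\}$.

A \emph{trace} on an ideal is a unitarily invariant linear functional. It is \emph{singular} if it vanishes on operators of finite rank. A positive trace satisfies $\varphi(A)\le\varphi(B)$ whenever $A,B\ge0$ and $\mu(A)\le\mu(B)$. If $\varphi$ is a positive singular trace on $\I^2$, then
\begin{equation}\label{square}
\varphi(|e^{iX}-1|^2)=\varphi(X^2),\quad X\in\I_{sa},
\end{equation}
because $|e^{ix}-1|^2/x^2\to1$ as $x\to0$.

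The basic examples are the Dixmier traces
$$\Tr_\omega(A)=\omega\Big(\frac1{\log(1+t)}\int_0^t\mu(s,A)\,ds\Big),\quad 0\le A\in\mathcal M_{1,\infty}.$$
Here $\mu(A)$ is viewed as a step function, $\mathcal M_{1,\infty}$ is the ideal on which the expression in brackets is bounded, and $\omega$ is a dilation invariant generalised limit. By~\cite{SUZ} one may also take $\omega$ exponentiation invariant. We denote by $\mathcal L_{1,\infty}$ the ideal generated by ${\rm diag}(1/n)$.

\subsection{Characters}
A \emph{character} of a group $G$ is a positive definite function $\chi$, constant on conjugacy classes, with $\chi(1)=1$. No continuity or measurability is required. The extreme points of the convex set of characters are called \emph{indecomposable}.

Every character has the form $\tau\circ\rho$, where $\rho$ is a unitary representation generating a von Neumann algebra $\mathcal N$ with a faithful normal tracial state $\tau$. A character occurring in a convex decomposition of $\chi$ has the form $\tau(a\rho(\cdot))$ with $a$ in the centre of $\mathcal N$. The character $\chi$ is indecomposable if and only if $\mathcal N$ is a factor, and indecomposable characters classify finite factor representations up to quasi-equivalence (see~\cite[Chapter 11]{BH}).

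The Cauchy--Schwarz inequality in $L_2(\mathcal N,\tau)$ gives
\begin{equation}\label{cov}
|\chi(gh)-\chi(g)\chi(h)|^2\le(1-|\chi(g)|^2)(1-|\chi(h)|^2).
\end{equation}

\begin{rem}\label{weak}
Let $\xi_n$ be unit vectors with $\langle\xi_n,\xi_m\rangle=c$ for all $n\neq m$. Then $\xi_n$ converges weakly to a vector $\xi$ with $\|\xi\|^2=c$. To see this, test against the vectors $\xi_m$ and their orthogonal complement.
\end{rem}

A symmetric real kernel $D$ vanishing on the diagonal is of \emph{negative type} if $\sum c_jc_lD(x_j,x_l)\le0$ for all real $c_j$ with $\sum c_j=0$. By Schoenberg's theorem~\cite{Sch} this holds exactly when $D(x,y)=\|b(x)-b(y)\|^2$ for a map $b$ into a real Hilbert space, and then $e^{-D}$ is positive definite. For every character $\chi$ the kernel $1-|\chi(g^{-1}h)|^2$ is of negative type.

\subsection{The Edrei--Voiculescu theorem}
The continuous indecomposable characters of $\bigcup_nU(n)$ are the functions in the following theorem (see also~\cite{B83,VK}).

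\begin{thm}\cite{E,V}\label{EV}
Let $\Phi$ be a continuous function on the unit circle $\T$ with $\Phi(1)=1$. The function $u\mapsto\det\Phi(u)$ is positive definite on every $U(n)$ if and only if
\begin{equation}\label{Phi}
\Phi(z)=e^{\gamma^+(z-1)+\gamma^-(z^{-1}-1)}\prod_{j\ge1}\frac{(1+\beta_j^+(z-1))(1+\beta_j^-(z^{-1}-1))}{(1-\alpha_j^+(z-1))(1-\alpha_j^-(z^{-1}-1))},
\end{equation}
where the parameters are nonnegative and summable, and $\beta_j^\pm\le1$.
\end{thm}

Such a function is holomorphic near $\T$, and its only possible zero on $\T$ is $-1$. The number $m=\Phi'(1)$ is real. We call $\Psi(x)=e^{-imx}\Phi(e^{ix})$ a \emph{centred Edrei function}. It satisfies
$$\Psi(x)=1+O(x^2),\qquad\Psi(x+2\pi)=\Psi(x)\Psi(2\pi).$$
In particular, $\det\Psi(X)$ is defined for self-adjoint $X\in\mathcal L_2$.

Boyer~\cite{B80} studied the Hilbert--Schmidt unitary group. The work closest to ours is that of Enomoto and Izumi~\cite{EI}, who classified the continuous characters of many unitary groups of operator algebras. For the $L_2$-unitary group of a ${\rm II}_\infty$ factor they obtain the functions $e^{-a\|u-1\|_2^2}$, formed with the normal trace. The group $U(H)$ has no strongly continuous representations of type ${\rm II}_1$ (see~\cite{N}), so continuity has to be given up here, just as normality is given up in Dixmier's theorem. The normal subgroups of the abstract group $U(H)$ were studied by de la Harpe~\cite{H}. To our knowledge, its characters have not been determined before.

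\subsection{The list of characters}
For an ideal $\I$ set
$$U_\I=U(H)\cap(1+\I)=\{e^{iX}:X\in\I_{sa}\}.$$
Then $\T U_\I=\T\times U_\I$ is a normal subgroup of $U(H)$. A \emph{circle-valued trace} on $\I$ is a unitarily invariant homomorphism $\Theta:(\I_{sa},+)\to\T$. We shall see that these are the homomorphisms which are trivial on the commutator space $[\I,B(H)]$; this space is described in~\cite{DFWW}. Fix a projection $p$ of rank one.

\begin{dfn}\label{adm}
An admissible collection $(\I,\eta,\Theta,\varphi,\Psi)$ consists of an ideal $\I$, a homomorphism $\eta:\T\to\T$, a circle-valued trace $\Theta$ on $\I$, a positive singular trace $\varphi$ on $\I^2$ and a centred Edrei function $\Psi$, such that
\begin{enumerate}
\item $\Psi\equiv1$ unless $0\ne\I\subset\mathcal L_2$;
\item $\Theta(2\pi p)\Psi(2\pi)=1$ if $\I\ne0$.
\end{enumerate}
\end{dfn}

With an admissible collection we associate the function
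\begin{equation}\label{main formula}
\chi(g)=\begin{cases}
\eta(z)\,\Theta(X)\,e^{-\varphi(X^2)}\det\Psi(X),& g=ze^{iX},\ z\in\T,\ X\in\I_{sa},\\
0,& g\notin\T U_\I.
\end{cases}
\end{equation}
It is well defined, since by condition (2) the value does not change when an eigenvalue of $X$ is shifted by $2\pi$.

Our main result (Theorem~\ref{main} below) is that \emph{formula~\eqref{main formula} is a bijection from the admissible collections onto the indecomposable characters $\chi\neq1$ of $U(H)$}. In Section~\ref{appl} we deduce that all traces on $B(H)$, normal or not, correspond to infinitely divisible characters (Theorem~\ref{all traces}), and we specialise the result to the ideals of noncommutative geometry (Theorem~\ref{NCG}).

\section{Characters generated by singular traces}

In this section we show that~\eqref{main formula} defines an indecomposable character. Group the terms of Dynkin's form of the Campbell--Hausdorff series according to the outermost letter. For $x,y\in B(H)$ of small norm this gives
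\begin{equation}\label{BCH}
\log(e^ye^x)=x+y+[x,F(x,y)]+[y,G(x,y)].
\end{equation}
Here $F$ and $G$ are absolutely convergent Lie series with real coefficients and no constant term. Their values are skew-adjoint if $x$ and $y$ are.

\begin{lem}\label{theta}
Let $\Theta$ be a circle-valued trace on $\I$. For $u\in U_\I$ close to $1$ in the uniform norm put $\Delta(u)=\Theta(-i\log u)$. There is $\delta>0$ such that
\begin{enumerate}
\item $\Theta=1$ on $\I_{sa}\cap[\I,B(H)]$;
\item $\Delta(uv)=\Delta(u)\Delta(v)$ if $u,v\in U_\I$ and $\|u-1\|,\|v-1\|<\delta$;
\item $\Delta(e^{-iY}e^{iX})=\Theta(X-Y)$ if $X,Y\in\I_{sa}$ and $\|X-Y\|<\delta/2$.
\end{enumerate}
\end{lem}
\begin{proof}
Extend $\Theta$ to $\I$ by $\Theta(T)=\Theta(\Re T)$. Then $\Theta(\lambda uT)=\Theta(\lambda Tu)$ for every unitary $u$ and every scalar $\lambda$. Every $A\in B(H)$ is a linear combination of unitaries, so $\Theta(AT)=\Theta(TA)$. This proves (1), and (2) follows from~\eqref{BCH}.

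For (3) put $w_j=e^{-ijY/n}e^{ijX/n}$, $0\le j\le n$. Then $\|w_j-1\|\le\|X-Y\|$ and $w_{j+1}=e^{-iY/n}w_je^{iX/n}$. For large $n$, part (2) gives $\Delta(w_{j+1})=\Delta(w_j)\Theta((X-Y)/n)$. Hence $\Delta(w_n)=\Theta(X-Y)$.
\end{proof}

\begin{prop}\label{pd}
For every admissible collection, \eqref{main formula} is a character of $U(H)$.
\end{prop}
\begin{proof}
Invariance under conjugation is clear. Extension by zero from a subgroup preserves positive definiteness, so it suffices to consider $U_\I$ with $\I\ne0$. By~\eqref{square}, the factor $e^{-\varphi(X^2)}$ takes the value $e^{-\varphi(|u-v|^2)}$ at $u^{-1}v$. It is positive definite by Schoenberg's theorem.

Let $\chi_1(e^{iX})=\Theta(X)\det\Psi(X)$, where $\Psi(x)=e^{-imx}\Phi(e^{ix})$. By admissibility, $\theta(e^{ix})=\Theta(xp)e^{-imx}$ is a homomorphism of $\T$. If $v-1$ has finite rank, then $\chi_1(v)=\theta(\det v)\det\Phi(v)$. By Theorem~\ref{EV}, $\chi_1$ is positive definite on the group of such $v$.

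Take $u_1,\dots,u_k\in U_\I$. Retaining the first $N$ eigenvalues of $u_j-1$, write $u_j=v_je^{iR_j}$, where $v_j-1$ has finite rank and $R_j\in\I_{sa}$. As $N\to\infty$, we have $R_j\to0$ in norm, and also in $\mathcal L_2$ if $\I\subset\mathcal L_2$. Choose a branch of the logarithm with $\log1=0$ whose cut avoids the countable spectra of all $u_j^{-1}u_l$. For large $N$ put
$$X_{jl}=-i\log(u_j^{-1}u_l),\qquad Y_{jl}=-i\log(v_j^{-1}v_l).$$
By the Cauchy integral formula, $Y_{jl}\to X_{jl}$ in the same norms. Since
$$e^{-iY_{jl}}e^{iX_{jl}}=(e^{-iY_{jl}}e^{-iR_j}e^{iY_{jl}})\,e^{iR_l},$$
Lemma~\ref{theta} gives $\Theta(X_{jl}-Y_{jl})=\Theta(R_l-R_j)$ for large $N$. Therefore the matrix
$$\Theta(X_{jl})\det\Psi(Y_{jl})=\overline{\Theta(R_j)}\,\chi_1(v_j^{-1}v_l)\,\Theta(R_l)$$
is positive semidefinite. The function $\det\Psi$ is continuous on the self-adjoint part of $\mathcal L_2$, because $\Psi(X)-1=Xh(X)X$ with $h$ continuous. So these matrices converge to $(\chi_1(u_j^{-1}u_l))$.
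\end{proof}

Let $\mathcal S$ be the set of $u\in U(H)$ for which $\ker(u-1)$ is infinite-dimensional. Note that $\mathcal S\cap\T U_\I\subset U_\I$. The next two lemmas reduce the study of characters to $\mathcal S$. Proving that a character vanishes by exhibiting orthogonal conjugates is a standard device; see e.g.~\cite{Be}.

\begin{lem}\label{conj}
If $g\in U(H)\setminus\T U_\I$, then $g$ has conjugates $g_1,g_2,\dots$ such that $g_n^{-1}g_m\in\mathcal S\setminus U_\I$ for all $n\ne m$.
\end{lem}
\begin{proof}
Choose strictly increasing finite-dimensional subspaces $V_k$ with dense union, such that $V_0=0$ and $g^{\pm1}V_k\subset V_{k+1}$. Then $g$ is block tridiagonal with respect to the spaces $V_{k+1}\ominus V_k$. For $j\in\mathbb Z/7\mathbb Z$ let $H_j$ be the sum of these spaces over $k\equiv j$. Let $G_{jl}$, $j\ne l$, be the unitary group of $H_j\oplus H_l$, acting as the identity on the complement. These groups together span $B(H)$.

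The centre of $B(H)/\I$ consists of scalars~\cite[Theorem 2.9]{Ca}. Hence for some $j,l$ the subgroup $\{h\in G_{jl}:hgh^{-1}-g\in\I\}$ is proper. It has infinite index, because every element of $G_{jl}$ has roots of all orders. Take $h_n$ in distinct left cosets and put $g_n=h_ngh_n^{-1}$. Then $g_n-g_m\notin\I$ for $n\neq m$. If $k\notin\{j,j\pm1,l,l\pm1\}$, all $g_n$ agree with $g$ on $H_k$. Thus $g_n^{-1}g_m\in\mathcal S$.
\end{proof}

\begin{lem}\label{determ}
Let $\chi_0$ be given by~\eqref{main formula}. If a character $\chi$ agrees with $\chi_0$ on $\T$ and on $\mathcal S$, then $\chi=\chi_0$.
\end{lem}
\begin{proof}
Write $\chi=\tau\circ\rho$. If $g\notin\T U_\I$, the vectors $\rho(g_n)$ provided by Lemma~\ref{conj} are orthonormal. Each has inner product $\chi(g)$ with $1$, so $\chi(g)=0$.

By~\eqref{cov} we have $\chi(zu)=\eta(z)\chi(u)$ for $z\in\T$. It remains to treat $e^{iX}$ with $X\in\I_{sa}$ of infinite rank. Order the nonzero eigenvalues of $X$ by decreasing modulus. For $N\ge2$ let $X_N$ be the part of $X$ corresponding to the eigenvalues numbered $N,2N,3N,\dots$. Comparison with the other residue classes gives $\varphi(X_N^2)\le\varphi(X^2)/N$, and the same holds for $\Tr$ if $\I\subset\mathcal L_2$. Hence $|\chi_0(e^{iX_N})|\to1$. Both $e^{iX_N}$ and $e^{i(X-X_N)}$ lie in $\mathcal S$, so~\eqref{cov} yields
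$$\chi(e^{iX})=\chi_0(e^{iX_N})\chi_0(e^{i(X-X_N)})+o(1)=\chi_0(e^{iX})+o(1).$$
Let $N\to\infty$.
\end{proof}

\begin{prop}\label{indec}
The character~\eqref{main formula} is indecomposable, and it determines its admissible collection.
\end{prop}
\begin{proof}
Let $\chi'=\tau(a\rho(\cdot))$ occur in a convex decomposition of $\chi$. Since $|\chi|=1$ on $\T$, we have $\chi'=\chi$ there. Let $u\in\mathcal S$. Choose conjugates $u_n$ of $u$ such that the operators $u_n-1$ have mutually orthogonal supports. By~\eqref{main formula}, $\chi(u_n^{-1}u_m)=|\chi(u)|^2$ for $n\ne m$. Thus the bounded sequence $\rho(u_n)-\chi(u)$ is orthogonal and tends weakly to zero. It follows that $\chi'(u)=\lim\tau(a\rho(u_n))=\chi(u)$. By Lemma~\ref{determ}, $\chi'=\chi$.

Clearly $\eta=\chi|_\T$. A compact self-adjoint $X$ with $\|X\|<\pi$ belongs to $\I$ if and only if $\chi(e^{iX})\ne0$, so $\I$ is determined. Suppose $\I\neq0$ and two collections give the same character. Near $0$, the quotient of their Edrei functions is the restriction of a homomorphism $\mathbb R\to\T$. This homomorphism is $1+O(x^2)$, hence trivial. So $\Psi$ is determined. Finally, $\varphi$ and $\Theta$ are recovered from the modulus and the phase of $\chi(e^{iX})/\det\Psi(X)$ for $\|X\|<\pi$.
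\end{proof}

\section{Singular traces generated by characters}

Let $\chi$ be a character of $U(H)$. For a unitary $u$ on any separable Hilbert space, possibly finite-dimensional, put
$$\kappa(u)=\chi(u\oplus1_H),$$
where the direct sum is identified with $H$ by any unitary. Then $\kappa$ is a character of each of these unitary groups, and $\kappa=\chi$ on $\mathcal S$. We call $\chi$ \emph{multiplicative} if $|\chi|=1$ on $\T$ and $\kappa(u\oplus v)=\kappa(u)\kappa(v)$ for all $u,v$.

The first lemma is a version of the multiplicativity theorems of Thoma~\cite{T} and Voiculescu~\cite{V}.

\begin{lem}\label{mult}
Every indecomposable character of $U(H)$ is multiplicative.
\end{lem}
\begin{proof}
The algebra $\mathcal N$ is a factor, so $\rho(z)$ is a scalar for $z\in\T$. A \emph{copy} of $v$ will mean a unitary on $H$ which is equivalent to $v$ on a subspace, called its carrier, and is the identity on the complement. Let $v_n$ be copies with mutually orthogonal carriers. Then $\chi(v_n^{-1}v_m)=\kappa(v^{-1}\oplus v)$ for $n\ne m$. By Remark~\ref{weak}, $\rho(v_n)$ converges weakly to some $a\in\mathcal N$.

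We claim that $a$ does not depend on the sequence. Two sequences carried by orthogonal subspaces have the same limit, since they can be interlaced. Given two arbitrary sequences, pass to subsequences carried by subspaces $K,K'$ of infinite codimension. Choosing vectors inductively, we find infinite-dimensional subspaces $E\subset K^\perp$ and $E'\subset K'^\perp$ with $E\perp E'$. Comparison of sequences carried by $K,E,E',K'$, in this order, proves the claim.

Consequently $a$ commutes with $\rho(U(H))$, so $a=\tau(a)=\kappa(v)$. Take a copy $u_0$ of $u$ and a sequence $v_n$ whose carriers are orthogonal to that of $u_0$. Then $\kappa(u\oplus v)=\tau(\rho(u_0)\rho(v_n))\to\kappa(u)\kappa(v)$.
\end{proof}

Until Theorem~\ref{main} we fix a multiplicative character $\chi\ne1$. For a unit vector $e$ let $r_e=1-2\langle\cdot,e\rangle e$. If $|\langle e,e'\rangle|=\cos\alpha<1$, then $r_er_{e'}$ has the eigenvalues $e^{\pm2i\alpha}$ on the span of $e,e'$ and is the identity on the complement.

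\begin{lem}\label{noncompact}
If $u-1$ is not compact, then $\kappa(u)=0$.
\end{lem}
\begin{proof}
Let $z\ne1$ belong to the essential spectrum of $u$, and suppose $\kappa(u)\ne0$. By the spectral theorem, for each $N$ we can write $u=u_1\oplus\dots\oplus u_N$ with $z$ in the essential spectrum of every summand. For large $N$ some summand has $|\kappa(u_j)|^2>1/2$. Put $g=u_j\oplus1_H$.

Choose an integer $k$ such that $\alpha=\pi/(2k)$ satisfies $\cos\alpha>|1+z|/2$. On the unit sphere of any closed subspace of finite codimension, $|\langle ge,e\rangle|$ takes the value $1$ and values arbitrarily close to $|1+z|/2$. Hence it takes the value $\cos\alpha$. Inductively, we find unit vectors $e_n$ with $|\langle ge_n,e_n\rangle|=\cos\alpha$ for which the planes ${\rm span}(e_n,ge_n)$ are mutually orthogonal.

Let $s=\prod_nr_{e_{2n}}$ and $w=sgsg^{-1}$. The eigenvalues of $w$ are $1,e^{2i\alpha},e^{-2i\alpha}$, each of infinite multiplicity. Thus $w\oplus w$ is equivalent to $w$, and $\chi(w)=\chi(w)^2$. Applying~\eqref{cov} to $sgs$ and $g^{-1}$, we get $|\chi(w)|\ge2|\chi(g)|^2-1>0$. Hence $\chi(w)=1$, that is, $\rho(w)=1$.

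The operator $w^k$ is a symmetry with both eigenspaces infinite-dimensional. So $\ker\rho$ contains all such symmetries. Any symmetry is a product of two of them, and every unitary is a product of four symmetries~\cite{HK}. Therefore $\chi=1$, a contradiction.
\end{proof}

Next, we study the modulus of $\kappa$. Let $s=(s_n)$ be a finite or null sequence in $[0,4]$. Choose a diagonal unitary $w$ with $|w_n-1|^2=s_n$ and set
$$L(s)=-\log|\kappa(w)|^2=-\log\kappa(w\oplus w^*)\in[0,\infty].$$
The last expression depends only on the nonzero terms of $s$, counted with multiplicity. The functional $L$ is additive under concatenation of sequences, and
$$|\kappa(u)|^2=e^{-L(\mu(u-1)^2)},\quad u\in U_{\mathcal K}.$$

\begin{lem}\label{monotone}
If $s\le s'$, then $L(s)\le L(s')$.
\end{lem}
\begin{proof}
Put $a_n=(1-s_n/4)^{1/2}$ and $b_n=(1-s'_n/4)^{1/2}\le a_n$. Take an orthonormal system $e,e',e'',e'_j,e''_j$ ($j\ge1$) in $H$ and set
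\begin{align*}
x_{nj}&=\sqrt{b_n}\,e+\sqrt{a_n-b_n}\,e'+\sqrt{1-a_n}\,e_j',\\
y_{nj}&=\sqrt{b_n}\,e+\sqrt{a_n-b_n}\,e''+\sqrt{1-a_n}\,e_j''.
\end{align*}
The symmetries $g_j=\bigoplus_nr_{x_{nj}}$ and $h_j=\bigoplus_nr_{y_{nj}}$ satisfy
$$\kappa(g_jg_l)=\kappa(h_jh_l)=e^{-L(s)}\quad(j\ne l),\qquad\kappa(g_jh_l)=e^{-L(s')}.$$
By Remark~\ref{weak}, the corresponding vectors in the representation space of $\kappa$ have weak limits $\xi,\xi'$ with $\|\xi\|^2=\|\xi'\|^2=e^{-L(s)}$ and $\langle\xi,\xi'\rangle=e^{-L(s')}$. Apply the Cauchy--Schwarz inequality.
\end{proof}

For $z\in\T=U(1)$ put $f(z)=|\kappa(z)|^2$. We shall use the Cayley transform $c(X)=(1+iX/2)(1-iX/2)^{-1}$, for which
\begin{equation}\label{cayley}
c(X)-c(Y)=i(1-iX/2)^{-1}(X-Y)(1-iY/2)^{-1}.
\end{equation}

\begin{lem}\label{dich}
Either $\kappa(u)=0$ for all $u\ne1$, or $f$ has the form~\eqref{Phi}.
\end{lem}
\begin{proof}
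By Lemma~\ref{monotone}, $f(z)$ tends to $q=\sup_{z\ne1}f(z)$ as $z\to1$, $z\neq1$. If $q=0$, the first alternative follows from multiplicativity and Lemma~\ref{noncompact}. Let $q>0$. For self-adjoint $2\times2$ matrices $A,B$, formula~\eqref{cayley} gives
$$\lim_{t\downarrow0}|\kappa(c(tA)^{-1}c(tB))|^2=q^{{\rm rank}(A-B)}.$$
So there are unit vectors $\xi_A$ with $\langle\xi_A,\xi_B\rangle=q^{{\rm rank}(A-B)}$. Let $A_n$ be distinct projections of rank one and let $B_n=n\cdot1$, $n\ge2$. The difference of any two of these matrices is invertible. The weak limits $\xi=\lim\xi_{A_n}$ and $\xi'=\lim\xi_{B_n}$ therefore satisfy $\|\xi\|^2=\|\xi'\|^2=\langle\xi,\xi'\rangle=q^2$, so $\xi=\xi'$. Their inner products with $\xi_0$ are $q$ and $q^2$. Hence $q=1$.

The positive definite function $f$ is thus continuous at $1$, and so everywhere. Since $\det f(u)=|\kappa(u)|^2$ on $U(n)$, Theorem~\ref{EV} applies.
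\end{proof}

Assume now that the second alternative holds. Then $f(e^{ix})$ is a smooth even characteristic function, so for some $\nu\ge0$
\begin{equation}\label{nu}
f(e^{ix})=1-\nu x^2+O(x^4),\qquad 0\le1-f(e^{ix})\le\nu x^2.
\end{equation}
For a nonnegative null sequence $s$, let $L_\infty(s)$ be the infimum of $L$ over the sequences in $[0,4]$ obtained by deleting finitely many terms of $s$. This functional is monotone and additive under concatenation, and it depends only on the nonzero terms. It vanishes on finitely supported sequences. For $s\le4$ we have
\begin{equation}\label{split}
L(s)=\sum_nL(s_n)+L_\infty(s).
\end{equation}

The following lemma is the step at which linearity appears. Its proof ends with an elementary case of Gleason's frame function argument~\cite{G}.

\begin{lem}\label{homog}
If $L_\infty(s)<\infty$, then $L_\infty(\lambda s)=\lambda L_\infty(s)$ for every $\lambda\ge0$.
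\end{lem}
\begin{proof}
We may assume that $s$ is nonincreasing, $s\le2$ and $C=L(s)<\infty$. Put $\Lambda=L_\infty(s)$. For $1\le j\le N$ let $s^j$ be the subsequence indexed by $\{n>N:n\equiv j\bmod N\}$. The translates of this set by $0,-1,\dots,-(N-1)$ are disjoint, so Lemma~\ref{monotone} gives $L(s^j)\le C/N$. Let $w_j$ be a diagonal unitary corresponding to $s^j$.

If $e^{-C/N}>1/2$, then $\kappa(w_j^2)\ne0$ by~\eqref{cov}. The sequence corresponding to $w_j^2$ is $s^j(4-s^j)\ge2s^j$. Hence $L_\infty(2s)<\infty$. By iteration, $L_\infty(\lambda s)<\infty$ for all $\lambda$, and it suffices to prove the lemma for $\lambda\le1$.

For a projection $P\in M_3(\mathbb C)$ consider the unitary $w_j^P=1+(w_j-1)\otimes P$. We have $w_j^P-w_j^{P'}=(w_j-1)\otimes(P-P')$. If $d_1,d_2,d_3$ are the eigenvalues of $(P-P')^2$, then
$$|\kappa((w_j^P)^{-1}w_j^{P'})|^2=e^{-D_j(P,P')},\qquad D_j(P,P')=\sum_{l=1}^3L(d_ls^j)\le\frac{3C}N.$$
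The kernel $\sum_j(1-e^{-D_j})$ is of negative type and differs from $\sum_jD_j$ by at most $9C^2/N$. Letting $N\to\infty$, we see that
$$D(P,P')=\sum_{l=1}^3L_\infty(d_ls)$$
is of negative type. Write $D(P,P')=\|b(P)-b(P')\|^2$ with $b(0)=0$.

For commuting $P,P'$, polarisation gives $\langle b(P),b(P')\rangle=\Lambda\Tr(PP')$. Hence
$$b(P_1)+b(P_2)+b(P_3)=b(1)$$
for the three coordinate projections, because the difference has norm zero. For $P,P'$ of rank one, $(P-P')^2$ has the eigenvalues $1-t,1-t,0$, where $t=\Tr(PP')$. Thus
$$\langle b(P),b(P')\rangle=h(t):=\Lambda-L_\infty((1-t)s).$$
Take the inner product of the identity for $b(1)$ with $b(P)$, where $P$ has rank one. We obtain
$$h(t_1)+h(t_2)+h(t_3)=\Lambda\quad\text{whenever }t_l\ge0,\ t_1+t_2+t_3=1.$$
Since $h(0)=0$, it follows that $h(t_1+t_2)=h(t_1)+h(t_2)$ for $t_1+t_2\le1$. As $h$ is monotone, $h(t)=\Lambda t$.
\end{proof}

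Define
$$\I=\{T\in\mathcal K:L_\infty(\mu(T)^2)<\infty\},\qquad\varphi(T^*T)=\tfrac12L_\infty(\mu(T)^2),\quad T\in\I.$$
Since $\mu(S+T)\le2\mu(S\oplus T)$, Lemmas~\ref{monotone} and~\ref{homog} show that $\I$ is a nonzero ideal. By~\eqref{nu} and~\eqref{split}, $\I\subset\mathcal L_2$ if $\nu>0$, while $f\equiv1$ if $\nu=0$. By~\eqref{split} and Lemma~\ref{noncompact}, $\kappa$ vanishes on $U(H)\setminus U_\I$, and
\begin{equation}\label{modulus}
|\kappa(u)|^2=e^{-2\varphi(|u-1|^2)}\det f(u),\quad u\in U_\I.
\end{equation}
For $T\in\I$ put $Q(T)=\nu\Tr(T^*T)+2\varphi(T^*T)$, omitting the first term if $\nu=0$. Then $Q$ is monotone in $\mu(T)$ and homogeneous of degree $2$. From~\eqref{nu} and~\eqref{modulus},
\begin{equation}\label{Qbound}
1-|\kappa(e^{iX})|^2\le Q(X),\quad X\in\I_{sa}.
\end{equation}

\begin{prop}\label{trace}
The functional $\varphi$ extends to a positive singular trace on $\I^2$.
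\end{prop}
\begin{proof}
Only additivity on the positive cone needs proof. By~\eqref{nu} and~\eqref{modulus},
$$-\log|\kappa(u)|^2=(1+o(1))\,Q(u-1)\quad\text{as }\|u-1\|\to0,\ u\in U_\I.$$
Let $X,Y\in\I_{sa}$. By~\eqref{cayley}, the sequence $\mu(c(tX)-c(tY))$ lies between $(1-o(1))t\mu(X-Y)$ and $t\mu(X-Y)$ as $t\downarrow0$. Therefore
$$Q(X-Y)=\lim_{t\downarrow0}t^{-2}\big(1-|\kappa(c(tX)^{-1}c(tY))|^2\big),$$
and this kernel is of negative type. Testing it at $0,X,X+Y,Y$ with alternating signs, we get
$$Q(X+Y)+Q(X-Y)\le2Q(X)+2Q(Y).$$
Substituting $X\pm Y$ for $X,Y$ gives the opposite inequality. Hence $Q$ satisfies the parallelogram law on $\I_{sa}$, and so does $X\mapsto\varphi(X^2)$.

For $0\le A,B\in\I^2$ identify $H$ with $H\otimes\mathbb C^3$ and take
$$X=A^{1/2}\otimes(e_{12}+e_{21}),\qquad Y=B^{1/2}\otimes(e_{13}+e_{31}).$$
Up to zero summands, $X^2$, $Y^2$ and $(X\pm Y)^2$ are equivalent to two copies of $A$, $B$ and $A+B$, respectively. The parallelogram law now reads $\varphi(A+B)=\varphi(A)+\varphi(B)$.
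\end{proof}

It remains to find the phase of $\kappa$. It may be discontinuous, so the Trotter formula is of no use and we need an exact identity. The next lemma is known for matrices; its method is due to Kashiwara--Vergne~\cite{KV} and Rouvi\`ere~\cite{R}. We include the proof for $B(H)$.

\begin{lem}\label{KV}
Let $X,Y\in B(H)$ be self-adjoint. For all small $t>0$ we have $e^{it(X+Y)}=e^{itX_t}e^{itY_t}$, where $X_t$ and $Y_t$ are unitarily equivalent to $X$ and $Y$, respectively.
\end{lem}
\begin{proof}
For skew-adjoint $x,y$ define skew-adjoint operators
$$a=\frac{t\,\ad_x}{e^{-t\,\ad_x}-1}\,\frac{F(tx,ty)}t,\qquad b=\frac{t\,\ad_y}{1-e^{t\,\ad_y}}\,\frac{G(tx,ty)}t.$$
They depend analytically on $(t,x,y)$ near $(0,iX,iY)$. Solve $\dot x=[a,x]$, $\dot y=[b,y]$ with $x(0)=iX$, $y(0)=iY$. Then $x(t)=g(t)x(0)g(t)^{-1}$, where the unitary $g(t)$ solves $\dot g=ag$, $g(0)=1$. The same applies to $y(t)$. For $V=e^{tx}e^{ty}$, formula~\eqref{BCH} gives
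\begin{align*}
\dot V&=e^{tx}\big(x+y+(e^{-t\,\ad_x}-1)a+(1-e^{t\,\ad_y})b\big)e^{ty}\\
&=t^{-1}e^{tx}\log(e^{ty}e^{tx})e^{ty}=t^{-1}(\log V)V.
\end{align*}
So $\dot V$ commutes with $V$, and $t^{-1}\log V$ is constant. Its limit at $0$ is $i(X+Y)$.
\end{proof}

\begin{prop}\label{phase}
There are a circle-valued trace $\Theta$ on $\I$ and a centred Edrei function $\Psi$, satisfying the conditions of Definition~\ref{adm}, such that
$$\kappa(e^{iX})=\Theta(X)e^{-\varphi(X^2)}\det\Psi(X),\quad X\in\I_{sa}.$$
\end{prop}
\begin{proof}
By~\eqref{cov} and~\eqref{Qbound},
\begin{equation}\label{cov2}
|\kappa(e^{iX}e^{iY})-\kappa(e^{iX})\kappa(e^{iY})|\le\sqrt{Q(X)Q(Y)}.
\end{equation}
Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and put $\Theta(X)=\lim_{n\to\mathcal U}\kappa(e^{iX/n})^n$. This function is unitarily invariant, and $|\Theta|=1$ by~\eqref{Qbound}. Lemma~\ref{KV} and~\eqref{cov2} give
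$$\kappa(e^{i(X+Y)/n})=\kappa(e^{iX/n})\kappa(e^{iY/n})+O(n^{-2}).$$
Hence $\Theta$ is a circle-valued trace.

Put $k(X)=\kappa(e^{iX})/\Theta(X)$. Applying~\eqref{cov2} to $jX/n$ and $X/n$ and summing over $j<n$, we get $|\kappa(e^{iX})-\kappa(e^{iX/n})^n|\le Q(X)/2$. Thus
\begin{equation}\label{kbound}
|k(X)-1|\le Q(X)/2.
\end{equation}
The function $t\mapsto k(tX)$ is positive definite on $\mathbb R$, and it is continuous by~\eqref{kbound}.

Let $\Psi(x)=k(xp)$. Then $\Theta(2\pi p)\Psi(2\pi)=1$. Choose a real $m$ with $\Theta(2\pi p)=e^{2\pi im}$, and define a homomorphism of $\T$ by $\theta(e^{ix})=\Theta(xp)e^{-imx}$. The function $\Phi(e^{ix})=e^{imx}\Psi(x)=\kappa(e^{ix})/\theta(e^{ix})$ is continuous on $\T$, and $\det\Phi(u)=\kappa(u)/\theta(\det u)$ is positive definite on every $U(n)$. By Theorem~\ref{EV} and~\eqref{kbound}, $\Psi$ is a centred Edrei function. If $\I\not\subset\mathcal L_2$, then $\nu=0$, and~\eqref{kbound} gives $\Psi\equiv1$.

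Let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of $X\in\I_{sa}$ in order of decreasing modulus, and let $X_N$ be obtained by replacing the first $N$ of them by zero. Multiplicativity gives
$$k(tX_N)=k(tX_M)\prod_{N<n\le M}\Psi(t\lambda_n),\quad 0\le N<M.$$
Since $\sum_n|\Psi(t\lambda_n)-1|<\infty$, the limit $h(t)=\lim_Nk(tX_N)$ exists, and $k(tX)=h(t)\det\Psi(tX)$. The function $h$ is positive definite and $|h(t)-1|\le t^2Q(X)/2$. In particular, it is a characteristic function. By~\eqref{modulus} and~\eqref{square},
$$h(t)\overline{h(t)}=e^{-2t^2\varphi(X^2)}.$$
Cram\'er's theorem~\cite{Cr} states that every convolution factor of a Gaussian law, possibly degenerate, is Gaussian. So $h(t)=e^{i\beta t-t^2\varphi(X^2)}$ for some real $\beta$. Since $h(t)=1+O(t^2)$, we have $\beta=0$.
\end{proof}

We can now prove the classification theorem.

\begin{thm}\label{main}
For a character $\chi\ne1$ of $U(H)$ the following are equivalent:
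\begin{enumerate}
\item $\chi$ is indecomposable;
\item $\chi$ is multiplicative;
\item $\chi$ is given by~\eqref{main formula} for an admissible collection $(\I,\eta,\Theta,\varphi,\Psi)$.
\end{enumerate}
The collection is unique, and the factor generated by $\chi$ is of type ${\rm II}_1$.
\end{thm}
\begin{proof}
Lemma~\ref{mult} shows that (1) implies (2). Assume (2). By~\eqref{cov}, $\eta=\chi|_\T$ is a homomorphism. In the first case of Lemma~\ref{dich} take $\I=0$, with $\Theta,\varphi,\Psi$ trivial. In the second case take the objects of Propositions~\ref{trace} and~\ref{phase}. In both cases $\chi$ agrees with~\eqref{main formula} on $\T$ and on $\mathcal S$, and Lemma~\ref{determ} gives (3).

Proposition~\ref{indec} shows that (3) implies (1) and gives uniqueness. By Lemma~\ref{conj}, the finite factor $\mathcal N$ contains an infinite orthonormal sequence, so it is of type ${\rm II}_1$.
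\end{proof}

\begin{cor}\label{integral}
The set of indecomposable characters of $U(H)$ is compact in the topology of pointwise convergence. Every character of $U(H)$ is the barycentre of a unique Radon probability measure on this set.
\end{cor}
\begin{proof}
The characters form the tracial state space of the full group $C^*$-algebra, which is a Choquet simplex~\cite[Theorem 3.1.18]{Sa}. Its extreme boundary is closed, because multiplicativity is a closed condition.
\end{proof}

\section{Dixmier traces and finite factor representations}\label{appl}

Dixmier's theorem concerns \emph{traces on $B(H)$}, that is, additive homogeneous maps $\psi:B(H)_+\to[0,\infty]$ with $\psi(T^*T)=\psi(TT^*)$. For $\psi\ne0$ put
$$\chi_\psi(zu)=e^{-\psi(|u-1|^2)},\quad z\in\T,\ u\in U_{\mathcal K},$$
and let $\chi_\psi=0$ outside $\T U_{\mathcal K}$. For $\psi=0$ put $\chi_\psi=1$. A nonnegative character $\chi$ is called \emph{infinitely divisible} if $\chi^t$ is a character for every $t>0$.

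\begin{thm}\label{all traces}
The map $\psi\mapsto\chi_\psi$ is a bijection from the set of all traces on $B(H)$, normal or not, onto the set of nonnegative infinitely divisible indecomposable characters of $U(H)/\T$.
\end{thm}
\begin{proof}
Let $\psi\ne0$. Then $\psi(1)=\infty$, so $\psi$ is finite exactly on the positive cone of an ideal $\I^2$. If $\I=0$, then $\chi_\psi$ is the indicator of $\T$, which has the form~\eqref{main formula}. Otherwise put $\gamma=\psi(p)$. Finite rank truncations show that $\psi\ge\gamma\Tr$. Hence $\I\subset\mathcal L_2$ if $\gamma>0$, and $\varphi=\psi-\gamma\Tr$ is a positive singular trace on $\I^2$. So $\chi_\psi$ has the form~\eqref{main formula}, with $\eta=\Theta=1$ and $\Psi(x)=\exp(-\gamma|e^{ix}-1|^2)$. Also $\chi_\psi^t=\chi_{t\psi}$. The map is injective, since every positive compact operator of norm at most $4$ equals $|u-1|^2$ for some $u\in U_{\mathcal K}$.

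Conversely, let $\chi\ge0$ be infinitely divisible and given by~\eqref{main formula}, with $\eta=1$. We may assume $\I\ne0$. By Theorem~\ref{EV}, each function $f^{1/n}$ has the form~\eqref{Phi}, and so is meromorphic on $\mathbb C\setminus\{0\}$. The order of a zero or pole of $f$ there is divisible by every $n$, so there are none. Thus $f(z)=z^ke^{\gamma^+(z-1)+\gamma^-(z^{-1}-1)}$. On $\T$ we get $f=|f|=e^{-2\gamma|z-1|^2}$ for some $\gamma\ge0$. By~\eqref{modulus}, $\chi=\chi_\psi$, where $\psi$ equals $\gamma\Tr+\varphi$ on the positive cone of $\I^2$ and is infinite elsewhere.
\end{proof}

For the ideals used in noncommutative geometry, the singular trace is the only parameter that survives. Write $\mathcal L_{2,\infty}=\mathcal L_{1,\infty}^{1/2}$ and $X_0={\rm diag}(n^{-1/2})$. Let $\mathcal P$ be the cone of positive traces on $\mathcal L_{1,\infty}$, with the topology of pointwise convergence.

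\begin{thm}\label{NCG}
{\rm(1)} Let $\mathcal J$ be $\mathcal M_{1,\infty}$ or $\mathcal L_{1,\infty}$, and let $\I=\mathcal J^{1/2}$. The indecomposable characters of $U(H)$ which are trivial on $\T$ and nonzero exactly on $\T U_\I$ correspond bijectively to the positive traces $\varphi$ on $\mathcal J$, by the formula
$$\chi(u)=e^{-\varphi(|u-1|^2)},\quad u\in U_\I.$$

{\rm(2)} Let $\chi$ be a positive definite function on $U_{\mathcal L_{2,\infty}}$, invariant under conjugation by $U(H)$, such that $\chi(e^{itX_0})\to\chi(1)=1$ as $t\to0$. Then there is a unique Radon probability measure $\sigma$ on $\mathcal P$ such that
$$\chi(u)=\int_{\mathcal P}e^{-\varphi(|u-1|^2)}\,d\sigma(\varphi),\quad u\in U_{\mathcal L_{2,\infty}}.$$
\end{thm}
\begin{proof}
(1) Since $\mathcal J\not\subset\mathcal L_1$, every positive trace on $\mathcal J$ is singular, and $\Psi\equiv1$. By~\cite[Theorem 5.6]{DFWW}, a self-adjoint $X\in\I$ lies in $[\I,B(H)]$ if the diagonal operator formed by the Ces\`aro means of its eigenvalues, ordered by decreasing modulus, belongs to $\I$. This holds for all $X\in\I_{sa}$. For $\mathcal L_{2,\infty}$ it is immediate, and for $\mathcal M_{1,\infty}^{1/2}$ it follows from Hardy's inequality applied to initial segments of $\mu(X)$. So $\Theta=1$ by Lemma~\ref{theta}, and Theorem~\ref{main} applies.

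(2) Extend $\chi$ by zero to $U(H)$, and let $\sigma_0$ be its representing measure from Corollary~\ref{integral}. Let $E$ be the open set of indecomposable characters which do not vanish at $e^{iX_0}$. It consists of $1$ and the characters whose ideal contains $\mathcal L_{2,\infty}$. The remaining ones vanish at $e^{itX_0}$ for $0<t\le1$. Hence $\sigma_0(E)\ge|\chi(e^{itX_0})|\to1$.

As in (1), each element of $E$ restricts to $e^{-\varphi(|u-1|^2)}$ on $U_{\mathcal L_{2,\infty}}$, and $\varphi\in\mathcal P$ depends continuously on it. Let $\sigma$ be the image of $\sigma_0$.

The sets $\{\varphi\in\mathcal P:\varphi(X_0^2)\le r\}$ are compact. By the Stone--Weierstrass theorem, the functions $e^{-\varphi(A)}$, where $A\in\mathcal L_{1,\infty}$ dominates a positive multiple of $X_0^2$, span a dense subspace of $C_0(\mathcal P)$. Since $\varphi(A)=\varphi(\min\{A,4\})$, their integrals are values of $\chi$. So $\sigma$ is unique.
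\end{proof}

\begin{rem}
By Theorem~\ref{NCG}, distinct Dixmier traces generate disjoint ${\rm II}_1$ factor representations of $U(H)$. A positive $T\in\mathcal M_{1,\infty}$ is measurable for a class of positive traces exactly when the corresponding characters agree at $e^{iT^{1/2}}$. If $\omega$ is exponentiation invariant, the Lidskii formula of~\cite{SUZ} expresses the character of $\Tr_\omega$ through the eigenvalues $z$ of $u$:
$$\chi(u)=\exp\Big(-\omega\Big(\frac1{\log(1+t)}\sum_{|z-1|^2>1/t}|z-1|^2\Big)\Big),\quad|u-1|^2\in\mathcal M_{1,\infty}.$$
\end{rem}

\end{document}
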